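\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{xspace}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\telebr}{\textsc{Telephone Broadcasting}\xspace}
\newcommand{\bropt}{{\boldsymbol{br}^*}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\len}{len}

\title{On the Approximability of Telephone Broadcasting\\ \Large{A $\log^{\eps} n$ Factor for General Graphs in Polynomial Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
In \telebr, a message must travel from a source to all $n$ vertices of an undirected graph in as few rounds as possible, and every informed vertex may call one neighbor per round. For two decades, the best approximation factor for general graphs has been the $\oh(\log n/\log\log n)$ of Elkin and Kortsarz.

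We show that the exponent of the logarithm can be made arbitrarily small. For every fixed $\eps>0$, we give a randomized polynomial-time algorithm with an approximation factor of $\oh(\log^{\eps}n)$ on all undirected graphs. The algorithm rounds a fractional packing of shallow trees by a recursion of constant depth on the size of the trees.
\end{abstract}

\section{Introduction}

\telebr is one of the basic models of information dissemination~\cite{HHL}. A source vertex of an undirected graph holds a message. In every round, each vertex that has the message may pass it to one neighbor, and we want to finish early. The problem is easy on trees and NP-hard in general~\cite{SCH}.

Its approximability has been studied since the early 1990s. Kortsarz and Peleg~\cite{KP} obtained a constant factor with an additive term of $\oh(\sqrt n)$. Ravi~\cite{Ravi} related the problem to trees of small degree and small diameter and obtained a factor of $\oh(\log^2n/\log\log n)$. Bar-Noy, Guha, Naor and Schieber~\cite{BGNS} improved this to $\oh(\log n)$, and Elkin and Kortsarz~\cite{EK06} to $\oh(\log n/\log\log n)$. Recent papers still report this as the best factor~\cite{FH,KS}. On the negative side, a factor below $3$ is NP-hard, and broadcasting in directed graphs is hard within $\Omega(\sqrt{\log n})$ under a stronger complexity assumption~\cite{EK05}.

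Recent progress concerns restricted families. Aminian, Kamali, Seyed-Javadi and Sumedha~\cite{AKSS} proved NP-completeness for cacti, and gave constant factors for cacti and for graphs of bounded pathwidth. Egami et al.~\cite{Egami} improved the dependence on the pathwidth, and Bringolf et al.~\cite{BHKS} gave an approximation scheme for $k$-cycle graphs. Aminian et al.\ single out general graphs as a major open case.

The general algorithms of~\cite{Ravi,BGNS,EK06} work in phases. A phase connects the remaining vertices in small groups and keeps one representative of each group. Each phase may cost as much as the optimum, so the number of phases enters the approximation factor. To do much better, one must build very large groups in time close to the optimum.

\subsection{Contribution}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a randomized polynomial-time algorithm for \telebr that, with high probability, achieves an approximation factor of $\oh(\log^{\eps}n)$ on every undirected graph.
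\end{theorem}

The proof has three main parts.
\begin{itemize}
\item We show that it is enough to inform most of the vertices. Given $\log^{\oh(1)}n$ schemes such that each vertex is informed by half of them, we combine them into one scheme that informs everyone and is only slightly longer than each of them (Lemma~\ref{lem:combine}).
\item If a graph contains a shallow binary tree with $2^B$ terminals, we find a tree with $2^{\Omega(B)}$ terminals whose depth and degree are only slightly larger (Lemma~\ref{lem:growth}).
\item Our main contribution is a recursive algorithm that connects almost all terminals to the source by a shallow tree of small degree, or proves that even a fractional solution does not exist (Theorem~\ref{thm:partial}).
\end{itemize}

We use several known ideas. Pairing terminals along edge-disjoint paths of the optimal tree goes back to Ravi~\cite{Ravi}, and the greedy packing of small groups to Elkin and Kortsarz~\cite{EK06}. Using a rounding procedure as a separation oracle is the round-or-cut method of Carr et al.~\cite{CFLP}. We also use exponential congestion prices~\cite{AAFPW}, a rounding theorem of Harris and Srinivasan~\cite{HS}, and conditionally independent copies, a device familiar from information theory~\cite{ZY}.

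\subsection{Paper Structure}
Section~\ref{sec:prelim} contains definitions and states Theorem~\ref{thm:partial}. Section~\ref{sec:schemes} derives Theorem~\ref{thm:main} from it. Sections~\ref{sec:tools} and~\ref{sec:growth} develop the tools for Theorem~\ref{thm:partial}, which is proved in Section~\ref{sec:rec}. Section~\ref{sec:end} lists open questions.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$. We write $\bropt(G,s)$ for the optimal number of rounds from source $s$, so $\bropt(G,s)\ge\log n$. We fix a small $\eps>0$, assume that $n$ is large, and set
\[
\kappa=\lceil\log\log n\rceil,\qquad r=\lceil\log^{\eps}n\rceil,\qquad K=\lceil\log^{\eps^2}n\rceil .
\]
Hidden constants may depend on $\eps$, except that those in $r^{\oh(1)}$ and $\log^{\oh(\eps)}n$ are absolute. We write $X\lesssim Y$ for $X\le Y\log^{\oh(1)}n$.

In a rooted tree, every internal vertex has one \emph{heavy} child, with a largest subtree. The other children, and the edges to them, are \emph{light}. A path from the root has at most $\log n$ light edges. Calling heavy children first therefore informs a tree of height $d$ and degree $\Delta$ within $d+\Delta\log n$ rounds.

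\begin{definition}
A \emph{network} is an undirected graph on $n^{\oh(1)}$ vertices, with integer capacities $1\le c(v)\le n^{\oh(1)}$ and edge lengths $\len(uv)\ge 1/c(u)+1/c(v)$. The lengths have a common denominator of size $n^{\oh(1)}$.
\end{definition}

Distances and depths in a network refer to $\len$. The vertices of any walk $P$ satisfy $\sum_{v\in P}1/c(v)\le1+\len(P)$. A subgraph \emph{has degrees at most $Ac$} if every vertex $v$ has degree at most $Ac(v)$ in it.

\begin{definition}
An \emph{instance} consists of a network, disjoint sets $S$ of \emph{sources} and $U$ of \emph{terminals}, a depth bound $\ell=\oh(\log n)$, and a \emph{size bound} $m=\oh(\log n)$.

A \emph{witness} is a rooted tree $R$ in the network, together with a set $U(R)$ of at most $2^m$ terminals of $R$ that includes all its leaves. The tree has depth at most $\ell$, each vertex has at most two children, and the root is its only source.

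A \emph{refutation} is a pair of nonnegative vectors $y$, $\pi$ such that $y(U(R))\le\pi(V(R))$ for every witness $R$, and $y(U)>\sum_v\pi(v)c(v)$.
\end{definition}

A refutation proves that no fractional combination of witnesses covers every terminal once and uses each vertex $v$ at most $c(v)$ times.

\begin{theorem}\label{thm:partial}
Fix $C$, and let $\eta=\log^{-C}n$. There is a randomized polynomial-time algorithm that, given an instance and weights on its terminals, with high probability outputs one of the following, where $\alpha=\log^{\oh(\eps)}n$:
\begin{enumerate}
\item a refutation;
\item a subgraph with degrees at most $\alpha c$ in which all but an $\eta$ fraction of the terminal weight is within distance $\alpha\ell$ of $S$.
\end{enumerate}
\end{theorem}

We call $\alpha$ the \emph{quality} of the algorithm. We need three standard facts.

\begin{theorem}[\cite{HS}]\label{thm:HS}
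Suppose that each of several items must choose one of its options, and that each option is a vector with entries in $[0,1]$ whose sum is at most $D$. If there is a fractional choice whose total is $\oh(1)$ in each coordinate, then an integral choice whose total is $\oh(\log(D+2))$ in each coordinate can be found in expected polynomial time.
\end{theorem}

\begin{observation}\label{obs:pair}
(a) The marked vertices of a rooted tree can be paired by edge-disjoint paths, where one of them is paired with the root if their number is odd.

(b) Suppose that each element of a set $A$ is joined to another element of $A$ or to an extra node $S$. Then $A$ is covered by disjoint stars, each centered at $S$ or containing at least two elements of $A$.
\end{observation}
\begin{proof}
For (a), pair from the bottom up. For (b), take a minimal set of edges that covers $A$.
\end{proof}

\begin{observation}\label{obs:load}
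Suppose that random vertex sets are chosen one after another, and that for each $v$ their conditional probabilities of containing $v$ sum to at most $c(v)$. Call $v$ \emph{overloaded} if it lies in at least $C\kappa c(v)$ of the sets, where $C\ge6$. Then a fixed walk $P$ meets an overloaded vertex with probability at most $(1+\len(P))\log^{-C}n$.
\end{observation}
\begin{proof}
By the Chernoff bound, $v$ is overloaded with probability at most $2^{-C\kappa c(v)}\le(\log^{-C}n)/c(v)$.
\end{proof}

\section{From Partial Trees to Broadcast Schemes}\label{sec:schemes}

\subsection{Informing Most Vertices}

\begin{lemma}\label{lem:most}
Given $T\ge\bropt(G,s)$ and weights on the vertices, we can find a scheme of $T\log^{\oh(\eps)}n$ rounds that informs $3/4$ of the weight.
\end{lemma}
\begin{proof}
Let $\tau=\lceil T/\log n\rceil$. The network contains $G$, whose vertices get capacity $\tau$. All other vertices get capacity $1$. For each $v\in V(G)$, add a clique consisting of $v$, new vertices $v_1,\dots,v_n$, and $n$ auxiliary vertices. For each $i$ and each neighbor $u$ of $v$, join $v_i$ to $u$ by a path with $\lceil i/\tau\rceil$ new inner vertices. Every edge $xy$ has length $1/c(x)+1/c(y)$. Let $S=\{s\}$, $U=V(G)\setminus\{s\}$ and $m=\lceil\log n\rceil$.

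An optimal broadcast tree gives a witness, as follows. Keep its heavy edges. If $u$ is a light child of $v$ and receives the $i$th call of $v$, reach $u$ from $v_i$. Connect $v$ to the required vertices $v_i$ by a binary tree in its clique. By Kraft's inequality, we can put $v_i$ at depth $\oh(1+\log(n_v/n_u))$ in this tree, where $n_v$ and $n_u$ are subtree sizes. The witness has depth $\oh(T/\tau+\log n)$. So for some $\ell=\oh(\log n)$ a single witness covers $U$, and no refutation exists.

Take the subgraph given by Theorem~\ref{thm:partial}. A \emph{connection} between $u$ and $v$ is the edge $uv$ or one of the added paths between their cliques, if the subgraph contains it. Its \emph{index at $v$} is $i$ if it ends at $v_i$, and $0$ if it ends at $v$. A vertex has at most $\alpha\tau$ connections of index $0$, and at most $\alpha$ of each other index. A connection of index $i$ has length at least $(i+1)/\tau$.

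Take a shortest-path tree from $s$ in the multigraph of connections, up to distance $\alpha\ell$. Each vertex calls its heavy child first and then the others by increasing index. A light edge of index $i$ takes at most $1+\alpha\tau+\alpha i$ rounds. The total along any path is $\oh(\alpha\tau\log n+\alpha^2\tau\ell)=\oh(\alpha^2T)$.
\end{proof}

\subsection{Combining Partial Schemes}

\begin{lemma}\label{lem:combine}
Let $M\le\log^2n$ be twice a power of $K^2$. Given $M$ schemes of $T\ge\log n$ rounds such that every vertex is informed by at least $M/2$ of them, we can find a scheme of $K^3\kappa^{\oh(1)}T$ rounds that informs all vertices.
\end{lemma}
\begin{proof}
If $T<\log^4n$, let $\tau=1$ and let $G_0$ have no edges. Otherwise, let $\tau=\lceil T/\log n\rceil$ and let $G_0$ consist of the heavy edges of the $M$ broadcast trees. Form a layered graph with nodes $(v,t)$. Join $(u,t)$ to $(v,t+1)$ by a \emph{free} arc if $u$ and $v$ are at most $\tau$ edges apart in $G_0$ (possibly $u=v$), and by a \emph{paid} arc if $uv\in E(G)$.

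Each scheme becomes a tree rooted at $(s,0)$, with at most $2\tau$ paid arcs at each node. A vertex $v$ joins the tree in a layer $t(v)$ and stays in it through free arcs. If $\tau=1$, then $t(v)$ is the round in which $v$ is informed. Otherwise, divide this round by $\tau$, round up, add twice the number of light edges above $v$, and add $1$ if $v$ is a heavy child. A light child is entered by a paid arc from its parent. A heavy child is entered by a free arc, from the top of its heavy path or from the vertex $\tau$ edges above it, whichever is closer. The number of layers is $N\lesssim1$, and we pad it to a power of two.

A \emph{pulse} sends information between two consecutive layers, in one direction, along all free arcs and some chosen paid arcs. Its \emph{load} at a node is the number of chosen arcs there. A pulse of load $\Delta\tau$ with $\Delta\ge1$ can be simulated in $\oh(\Delta\tau)$ rounds. Indeed, if $G_0$ has edges, a breadth-first forest of $G_0$ simulates the free arcs in $\tau+2M\log n=\oh(\tau)$ rounds. A \emph{program} is a sequence of pulses. If a program carries information from $x$ to $y$, its reverse carries information from $y$ to $x$.

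\begin{claim}
Let $\mu\le M$ be a power of $K^2$. In a dyadic interval of $w$ layers, let some nodes be sources and others terminals. Consider a family of trees directed toward later layers, each with its root as its only source and with at most $2\tau$ paid arcs at each node. Suppose that each source $x$ lies in at most $\rho(x)\mu$ trees, where $\rho(x)\ge2$, each other node lies in at most $K\mu$ trees, and each terminal lies in at least $\mu$ trees. Then we can find a program of $\kappa^{\oh(1)}w$ pulses that informs all terminals from the sources. Its load is $\oh(\rho(x)\kappa\tau)$ at each source $x$ and $\oh(K^3\kappa\tau)$ elsewhere.
\end{claim}

The lemma is the case $\mu=M/2$, with source $(s,0)$ and the last layer as terminals. We prove the claim by induction on $\mu$, which takes $\oh(1)$ values. For $\mu=1$, use all arcs of all trees.

Let $\mu\ge K^2$. Call a non-source \emph{busy} if it lies in at least $\mu/K$ trees. In each tree containing a busy node, follow the path from it back to the previous busy node or source, and record the smallest dyadic interval containing this path. There are at most $\log N+1\le K$ possible intervals. So the node can keep exactly $\mu/K^2$ paths with the same interval $I$.

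For each $I$, the kept paths, united within each original tree, satisfy the hypothesis with $\mu/K^2$ in place of $\mu$. The terminals are busy nodes in the second half of $I$. The sources lie in the first half. They are busy nodes, with $\rho=K^3$, or original sources $x$, with $K^2\rho(x)$ in place of $\rho(x)$. Run the resulting programs in the recursive order ``first half of $I$, then $I$, then second half of $I$''. This gives a program $P$ of $\kappa^{\oh(1)}w$ pulses that informs all busy nodes. Its only defect is the extra factor $K^2$ in the load at the original sources.

Let $P^\circ$ be $P$ without its paid arcs at original sources. Each terminal not informed by $P^\circ$ is informed in $P$ through a last use of such an arc. Group these terminals by that use, that is, by arc and pulse, and pick a representative of each group. The reverse of $P^\circ$, followed by $P^\circ$, informs each group from its representative.

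Pair the representatives in every tree by Observation~\ref{obs:pair}(a), and let each choose among its trees uniformly. The fractional load is $\oh(\rho(x)\tau)$ at a source $x$ and $\oh(K\tau)$ elsewhere. Theorem~\ref{thm:HS} makes the choice integral and loses a factor $\oh(\kappa)$. Each chosen path can be traversed by one backward and one forward sweep. Form stars by Observation~\ref{obs:pair}(b), and repeat with their centers, $\oh(\kappa)$ times. Every representative is then connected to a source or lies in a cluster of at least $K^2$ representatives, and $\oh(\kappa w)$ pulses spread information throughout each cluster.

By the integrality of bipartite matching, we can select one group in each cluster so that, at each source and pulse, at most a $K^{-2}$ fraction of the uses (rounded up) is selected. Run $P$ with only the selected uses, spread information within clusters and from the sources, and then run the reverse of $P^\circ$ and $P^\circ$. This proves the claim.
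\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Try every $T\le n$ and return the shortest complete scheme found. Consider $T=\bropt(G,s)$. Start with unit weights and apply Lemma~\ref{lem:most} $M$ times, each time doubling the weights of the vertices that were missed. Choose $M$ as in Lemma~\ref{lem:combine} and large enough that $n(5/4)^M<2^{M/2}$. The final total weight is at most $n(5/4)^M$, so no vertex is missed $M/2$ times. Lemma~\ref{lem:combine} gives a scheme of $T\log^{\oh(\eps)}n$ rounds. Rescaling $\eps$ completes the proof.
\end{proof}

\section{Tools for the Recursion}\label{sec:tools}

From now on, $w_z$ is the weight of terminal $z$ and $W$ is the total weight. By dropping very small weights, scaling and rounding, we assume that the weights are positive integers, that $W\le n^{\oh(1)}$, and that $W$ is at least the number of vertices. The error parameter $\zeta$ is $\log^{-C}n$ for a constant $C$ that we may choose as large as we like.

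\subsection{Querying a Fractional Solution}

We cannot compute a fractional combination of witnesses, but we can act as if we could ask questions about one. A \emph{statistic} is a nonnegative function of a witness. To \emph{query} it is to ask for its total over the combination. The statistics $[z\in U(R)]$ and $[v\in R]$ are always queried first, and their answers are $1$ and some $x_v\le c(v)$, respectively. Other answers are arbitrary nonnegative numbers. A \emph{cut} is a homogeneous linear inequality among the statistics that holds for every witness but is violated by the answers. A refutation is a special cut.

\begin{lemma}\label{lem:query}
Suppose that a polynomial-time procedure queries statistics in $\oh(1)$ adaptive rounds, and then succeeds or finds a cut. Suppose that the encoding lengths of the cuts have a polynomial bound that does not depend on the answers. Then in polynomial time we can make the procedure succeed, or find a refutation.
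\end{lemma}
\begin{proof}
Fix the answers of all rounds but the last. Run the ellipsoid method over the answers of the last round, with the procedure as separation oracle~\cite{GLS}. If it never succeeds, we obtain polynomially many cuts that no nonnegative answers satisfy. By Farkas' lemma, they combine to a cut that involves only the earlier rounds. Taking an extreme combination keeps its encoding length bounded. We have thus removed one round.

At the first round, Farkas' lemma gives $y$ and $\pi\ge0$ as in a refutation, except that $y$ may have negative entries. These can be replaced by zero, because we can remove terminals from $U(R)$ and prune $R$.
\end{proof}

The next lemma extends Theorem~\ref{thm:partial} to fractional solutions that exceed the capacities. The excess ends up at the roots of a constant number of forests.

\begin{lemma}\label{lem:stack}
Suppose that Theorem~\ref{thm:partial} holds with quality $\alpha$ for size bound $m+\oh(\kappa)$. Consider an instance with size bound $m$, and numbers $1\le L\lesssim1$ and $0\le D=\oh(\log n)$. Let $c^+=2^DLc$ on $S$ and $c^+=Lc$ elsewhere. Then we can find a refutation for the capacities $c^+$, or rooted forests $F_1,\dots,F_q$, with $q=\oh(1)$, such that:
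\begin{enumerate}
\item each forest has depth at most $\alpha\ell$ and at most $|U|$ leaves;
\item its degrees are at most $\alpha2^DLc$ at roots and at most $\alpha Kc$ elsewhere;
\item all but an $\oh(\zeta)$ fraction of the weight reaches $S$ by going to its root in $F_1$, from there to the root in $F_2$, and so on.
\end{enumerate}
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:query} with capacities $c^+$. Let $X_0=U$ and $X_i=\{v\notin S:x_v>K^ic(v)\}$ for $i\ge1$. Then $X_q=\emptyset$ for some $q=\oh(1)$. For $i=1,\dots,q$, apply Theorem~\ref{thm:partial} with error $\zeta$ and sources $S\cup X_i$. The capacities are $2^DLc$ on these sources and $Kc$ elsewhere. The terminals are the vertices of $X_{i-1}\setminus X_i$ reached so far, each with the weight that has reached it. If we get a subgraph, let $F_i$ be its shortest-path forest from the sources, pruned to the terminals within distance $\alpha\ell$.

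Suppose we get a refutation $(y,\pi)$ instead. Split an original witness $R$ into pieces by deleting the edge above each vertex of $X_i$. For $i=1$, the pruned pieces are witnesses of the call. So $y(U(R))\le\pi(V(R))$, and this is a cut.

For $i>1$, in each piece select every terminal $v$ of the call with probability $1/c(v)$. These probabilities sum to at most $2^m(1+\ell)$, so the selection can be made with at most $2^{m+\oh(\kappa)}$ terminals in every outcome. Taking expectations gives
\[
\sum_v\frac{y(v)}{c(v)}[v\in R]\le\sum_v\pi(v)[v\in R].
\]
On the answers, the left side is at least $K^{i-1}\sum_vy(v)$. Also, $x_v$ is at most $K^{i-1}$ times the capacity of $v$ in the call. So this inequality is a cut.
\end{proof}

\subsection{Overlaying and Merging Forests}

We will build one forest for each of $\oh(\log n)$ scales. Adding their degrees would be too expensive, but forests of very different sizes rarely meet.

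\begin{lemma}\label{lem:overlay}
Let $g$ range over $\oh(\log n)$ integers that are at least $d$ apart, and let $\omega\ge0$ and $1\le A\lesssim1$. Let $F_g$ be a rooted forest of depth $\lesssim1$, with degrees at most $Ac$ and with $\lesssim2^{\omega-g}W$ leaves. We can delete edges so that each $F_g$ gains at most $2^{-g}W$ roots and the union has degrees $\oh(1+(\omega+\kappa)/d)Ac$.
\end{lemma}
\begin{proof}
Let $Z_g$ be the set of vertices $v$ at which the forests $F_{g'}$ with $g'\ge g+\omega+C\kappa$ have total degree at least $c(v)$. Let $k\lesssim2^{-g-C\kappa}W$ be the number of leaves of these forests. We claim that $c(Z_g)\lesssim k$.

If $v\in Z_g$ and $c(v)$ is at least four times the number of forests, then the degrees of $v$ exceed two by at least $c(v)/2$ in total. The sum of all such excesses is at most $k$. The other vertices of $Z_g$ have $c(v)=\oh(\log n)$, so each path from a leaf to its root contains $\lesssim1$ of them. This proves the claim.

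Delete from $F_g$ all edges at $Z_g$. This creates at most $(A+1)c(Z_g)\le2^{-g}W$ roots if $C$ is large. At a vertex $v$, take the least $g$ for which $F_g$ keeps an edge. The forests with $g'\ge g+\omega+C\kappa$ contribute degree less than $c(v)$, and $\oh(1+(\omega+\kappa)/d)$ forests remain.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $t=\oh(r^2)$, and let $A_a\subseteq U$ have size $\lesssim2^{-a}W$ for $\oh(\log n)$ integers $a$. We can find a refutation, or a subgraph with degrees $r^{\oh(1)}c$ in which each $A_a$ lies within distance $r^{\oh(1)}\ell$ of $S\cup B_a$, for some sets $B_a$ of size at most $2^{-a-t}W$.
\end{lemma}
\begin{proof}
For a set $A\subseteq U$, consider the linear program in which each $z\in A$ sends one unit of flow to $S\cup(A\setminus\{z\})$ along paths of length at most $2\ell$, with at most $6c(v)$ units through each $v$.

Suppose it is infeasible. Then there are prices $\pi$ with $y(A)>6\sum_v\pi(v)c(v)$, where $y(z)$ is the least price of a path for $z$. Observation~\ref{obs:pair}(a) gives $y(U(R))\le6\pi(V(R))$ for each witness $R$. So $(y,6\pi)$ is a refutation.

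Otherwise, Theorem~\ref{thm:HS}, with entries $1/c(v)$, gives one path for each $z$, with total degrees $\oh(\kappa)c$. Observation~\ref{obs:pair}(b) then halves $A$. After $t+\oh(\kappa)$ halvings, at most $2^{-a-t-1}W$ elements of $A_a$ remain. Take a shortest-path forest from these and $S$ to $A_a$, and apply Lemma~\ref{lem:overlay} with $g=a+t+1$ and $\omega=t+1$.
\end{proof}

\subsection{Rounding Routes}

The algorithm maintains a \emph{base graph} of edges that it has already bought. A \emph{route} is a walk from a terminal to $S$ that is divided into $\lesssim1$ \emph{links}. The first vertex of each link is a \emph{hub}. The link and its hub have a common integer \emph{class} $0\le a=\oh(\log n)$. Some edges of a link are marked \emph{new}, and all its other edges are in the base graph.

A hub of class $a$ should be thought of as serving weight $2^a$. It needs only one link, however many routes pass through it.

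\begin{lemma}\label{lem:link}
Consider an explicit measure of total mass at most $W$ on routes of length at most $A\ell$, where $A\le\log n$. Suppose that, for all $a$ and $v$:
\begin{enumerate}
\item there are $\lesssim2^{-a}W$ hubs of class $a$;
\item the links of class $a$ with a new edge at $v$ have mass $\lesssim2^{a-\lambda}c(v)$.
\end{enumerate}
Let $\lambda$ be a large enough multiple of $\kappa$, in terms of $\zeta$ and the hidden factors. Then we can add edges with degrees $\oh(\kappa)c$ to the base graph so that every route, except for expected mass $\lesssim\zeta W$, starts within distance $(A+1)\ell$ of $S$.
\end{lemma}
\begin{proof}
Shorten each link to a simple path. Round its length up to a positive multiple of $\ell/k$, where $k\lesssim1$ bounds the number of links in a route. The \emph{key} of a link consists of its hub, its class, and the remaining length of the route. There are $\lesssim2^{-a}W$ keys of class $a$.

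Process the keys by increasing remaining length. A link is \emph{available} if it is the last of its route or the next key has been reached, and none of its new edges touches a currently overloaded vertex. If the available links of a key of class $a$ have mass at least $\zeta2^a$, choose one in proportion to mass, add its new edges, and declare the key reached.

By the second hypothesis and the choice of $\lambda$, Observation~\ref{obs:load} applies. So routes of expected mass at most $\zeta W$ meet a vertex that ever becomes overloaded. Consider any other route whose first key is not reached. Its link at its last unreached key was available. Such routes have mass less than $\zeta2^a$ per key of class $a$, hence $\lesssim\zeta W$ in total.
\end{proof}

\section{Growing a Large Tree}\label{sec:growth}

In this section lengths may be arbitrary rationals, and we only assume $1/c(u)+1/c(v)\lesssim\len(uv)$.

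\begin{lemma}\label{lem:growth}
There are a constant $\delta>0$ and $\beta=r^{\oh(1)}$ with the following property. Let $U$ be a vertex set, and suppose that some rooted binary tree of depth at most $\ell\lesssim1$ contains $2^B$ vertices of $U$. Then in polynomial time, with probability $1-2^{-n}$, we can find a tree that contains $2^{\delta B}$ vertices of $U$ and has diameter at most $\beta\ell$ and degrees at most $\beta c$.
\end{lemma}

\paragraph{Proof Overview.}
We repeatedly connect $k$ points into a group and replace the group by one point. A group has a center, found recursively, and long legs. The center uses only a slice of the depth of the unknown tree, and different rounds use different slices. So the recursive loss is paid once on the whole depth, and not once per round.

\begin{proof}
It suffices to succeed with constant probability, since we can repeat.

\emph{Blocks.} List the $2^B$ vertices of the unknown tree in depth-first order. They are the blocks of level $0$. A block of level $i$ is the union of $2^b$ consecutive blocks of level $i-1$, its children. The \emph{body} of a block is the least subtree containing it, and its \emph{top} is the highest vertex of the body. Among the bodies of one level, each edge lies in at most two and each vertex in at most four. Every block will keep $M$ of its children, and we ignore the others. The values of $b$ and $M$ are set below.

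\emph{Rounds.} We work with capacities $c'\le c$ and a group size $k$. Let $Q\lesssim1$ bound $\sum1/c'(v)$ over any path of length at most $\ell\log n$. Initially the \emph{points} are the vertices of $U$.

A round greedily packs \emph{groups}. A group is a tree, a union of at most $k$ paths, that connects $k$ points not yet used in this round. It must avoid the \emph{full} vertices, namely those whose total degree in this round has reached $c'$. A vertex is \emph{blocked} if it is full or a used point. At the end of the round, each group independently picks at most one of its vertices. It picks $v$ with probability
\[
\frac{\deg(v)/c'(v)+[v\text{ is one of its $k$ points}]}{3kQ}.
\]
The picked vertices are the points of the next round, and each represents one group that picked it. A set of $M/4$ blocked vertices contains no new point with probability at most $e^{-M/(12kQ)}$. We will have $M\ge kQ\log^3n$, so this is negligible. A point that exists after $J$ rounds represents a connected graph with $k^J$ vertices of $U$.

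\emph{Case 1: $B<r^3$.} Let $c'=c$, $k=r$, and $M=2^b$ with $b=\oh(\kappa)$. A group consists of shortest paths of length at most $\ell$ from one vertex to $k$ points. We claim that after round $j$ each body of level $2j$ contains a point. By induction, each body of level $2j-1$ contains $M/4\ge k$ points when the round starts. So it contains a blocked vertex when the round ends. A body of level $2j$ then contains $M/4$ blocked vertices, and hence a new point.

After $J=\lfloor B/(2b)\rfloor$ rounds we have $r^J=2^{\Omega(B)}$ vertices of $U$, with $\beta=\oh(r^4)$. If $J=0$, one shortest-path tree to $\min(r,2^B)$ vertices suffices.

\emph{Case 2: $B\ge r^3$.} Assume the lemma for exponents up to $B/r$, with parameters $\delta'\le1$ and $\beta'$. Let
\[
b=\lfloor B/r\rfloor,\quad M=2^{\lfloor b/2\rfloor},\quad k=\lfloor(M/4)^{\delta'/10}\rfloor,\quad c'=\lceil c/r\rceil,\quad J=\lfloor r/4\rfloor .
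\]
Since $b\ge r^2$, the number $k$ exceeds every fixed power of $\log n$.

Round the depth of each top down to a multiple of $\ell/r$. From the bottom up, give each block a \emph{profile}: it keeps $M$ children with a common profile, and appends the rounded depth of its own top. Profiles are monotone sequences, so there are at most $4^{r+1}$ on each level, and such children exist. The algorithm tries all profiles for a block of level $4J$. It thus knows numbers $\ell_j$, with $\sum_j\ell_j\le2\ell$, that bound the distance from a top of level $4j-1$ to the tops of its kept descendants of level $4j-4$.

In round $j$ we search for a group as follows, in the graph without the full vertices. A \emph{broom} has $k^3$ \emph{legs} and a \emph{crown}. The legs are paths of length at most $\ell$ ending at distinct unused points, with at most $c'(v)$ of them through each $v$. The crown consists of paths of length at most $\ell_j$ from one vertex to the starts of the legs.
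\begin{enumerate}
\item Greedily pack brooms so that each $v$ lies in at most $c'(v)$ crowns. To look for a broom, try each starting vertex and add legs greedily.
\item Let each crown mark at most one of its vertices, choosing $v$ with probability $1/(c'(v)k^3Q)$.
\item Recursively find a tree, the \emph{center}, that contains $k$ marks. Use depth $\ell_j$, capacities $c'$, and exponent $\log(M/4)$.
\item In the broom of each of these marks, choose one leg, and join it to the mark within the crown. The chosen legs must have distinct endpoints, and at most $c'(v)$ of them may pass through each $v$.
\end{enumerate}
The last step is possible greedily. Earlier legs exhaust at most $kQ$ vertices. Each of these has $c'\le k$, so it lies on at most $k$ legs of the current broom. Hence at most $k^2Q+k<k^3$ legs are excluded. A pruned shortest-path tree of the union is a group with diameter $\oh(\beta'\ell_j+\ell)$ and degrees $\oh(\beta')c'$.

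We claim that after round $j$ each body of level $4j$ contains a point. As in Case 1, it suffices to show that the search succeeds whenever some body of level $4j-1$ has no blocked vertex. Consider a block of level $4j-3$ inside it. Its children supply $M$ legs, from their tops to points. Each greedily chosen leg exhausts at most $Q$ vertices on average and uses one point, so $k^3$ legs exclude at most $4k^3(Q+1)<M$ of these. So when the packing of brooms stops, some vertex $v$ between the top of this block and the tops of its children lies in $c'(v)$ crowns. Each block of level $4j-2$ has $M/4$ such vertices, and one of them is marked with high probability. The body of level $4j-1$ therefore contains a binary tree of depth at most $\ell_j$ with $M/4$ marks. So the recursive call succeeds.

Take a point that exists after round $J$, and keep only the groups below it. There are $k^{J-j}$ of them in round $j$. Vertices with $c\ge r$ have total degree $\oh(J\beta')c'=\oh(\beta')c$. Vertices with $c<r$ have $c'=1$ and lie in at most one group per round. At most $2Qk^{J-j-1}$ of them lie in groups of round $j+2$ or later. Delete every group of round $j$ that contains such a vertex, together with everything below it. This loses at most a $2QJ/k\le1/2$ fraction of the vertices of $U$, and leaves each vertex with $c<r$ in at most two groups.

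We are left with $k^J/2=2^{\Omega(\delta'B)}$ vertices of $U$, and $\beta=\oh(\beta'+r)$. The recursion has depth $\oh(1/\eps)$, which completes the proof.
\end{proof}

\section{The Recursive Algorithm}\label{sec:rec}

In this section we prove Theorem~\ref{thm:partial}. The main step is the following.

\begin{lemma}\label{lem:step}
Let $m>r^2$. If Theorem~\ref{thm:partial} holds for size bound $2m/r$ with quality $\alpha\le\sqrt{\log n}$ and error $\zeta$, then it holds for size bound $m$ with quality $K^2\kappa^{\oh(1)}\alpha+r^{\oh(1)}$ and error $\eta$. Here $\zeta$ is a small enough inverse power of $\log n$, in terms of $\eta$.
\end{lemma}

\paragraph{Proof Overview.}
We follow the fractional paths from the terminals to the sources. The \emph{surplus} at a vertex is the logarithm of the number of alternatives over which the fractional solution is spread there. We cut each path into $\oh(r\kappa)$ \emph{segments}, within which the trees grow by a factor of about $2^{m/r}$ at most. A part of a segment on which the surplus does not drop much can be solved recursively (Section~\ref{sec:ladders}). The recursive solutions overload some vertices, so only a random subset of the edges at those vertices can be kept.

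A terminal with large surplus should survive this sampling, since it has many alternatives. However, the recursive solution may hang all of them from the same sampled edge. We therefore let the terminal use the recursive solutions of conditionally independent copies of its own path (Section~\ref{sec:itin}). Between segments we gather terminals directly, by Lemma~\ref{lem:growth} (Section~\ref{sec:gather}). This costs $r^{\oh(1)}$, which is added to $\alpha$ and does not multiply it.

\paragraph{Parameters.}
Several steps \emph{discard} paths of expected mass $\lesssim\zeta W$. The hidden factors in these bounds count indices and labels, and their exponents are absolute. We choose $\zeta$ so that the total expected loss is at most $\eta W/4$. We then choose a small constant $\xi>0$. Finally we choose $\lambda$, $\theta_0$ and $\lambda^*$, in this order. Each is a multiple of $\kappa$ by a constant that is large in terms of the earlier choices.

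By Lemma~\ref{lem:query}, we may stop whenever we find a cut. In particular, we may assume that the answers satisfy any polynomially many explicit linear relations that hold for all witnesses.

\subsection{Traces and Segments}

In a witness $R$, the \emph{trace} of $z\in U(R)$ is the path from $z$ to the root.

\subparagraph*{First round of queries.}
Let $p_R(v)$ be the weight of the terminals whose traces contain $v$, and let $p(v)$ be the answer. The \emph{level} of $v\notin S$ is $\lev(v)=\max(0,\lfloor\log(p(v)/c(v))\rfloor)$. Sources have level $\infty$. Since $\sum_vp(v)/c(v)\le(1+\ell)W$, we have
\begin{equation}\label{eq:level}
p(v)\le2^{\lev(v)+1}c(v),\qquad |V_g|\lesssim2^{-g}W,\quad\text{where }V_g=\{v\notin S:\lev(v)\ge g\}.
\end{equation}

The \emph{records} of a trace are its first vertex and all vertices whose level exceeds every earlier level. The \emph{cohort} of the first record $z$ is $\{z\}$. The cohort of a later record $v$ consists of all terminals of $U(R)$ whose traces have $v$ as a record and enter it by the same edge. The \emph{rank} of a record is the integer part of the logarithm of the weight of its cohort. Along a trace, the cohorts are nested and the ranks do not decrease.

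\subparagraph*{Second round of queries.}
Query the weight of the terminals whose traces have $v$ as a record of rank $h$, and let $N(v,h)$ be the answer. A vertex has at most three cohorts, so
\begin{equation}\label{eq:N}
N(v,h)\le6\cdot2^hx_v\le6\cdot2^hc(v).
\end{equation}
A record $v\notin S$ of rank $h$ is \emph{poor} if $N(v,h)<\zeta2^{\lev(v)}$. Otherwise its \emph{surplus} is $\sigma=\max(0,\lceil h-\log N(v,h)\rceil)$. In that case
\begin{equation}\label{eq:surplus}
N(v,h)\ge2^{h-\sigma},\qquad\text{and}\qquad h\ge\lev(v)+\sigma-\oh(\kappa)\ \text{ if }\sigma>0 .
\end{equation}

We divide the records of a trace, except the source, into consecutive \emph{segments}. Suppose that a segment starts at a record of rank $h$ and surplus $\theta$.
\begin{itemize}
\item If $\theta<\theta_0$, the segment is \emph{low}. It continues while the rank is at most $h+m/r$.
\item Otherwise it is \emph{high}. It continues while the rank is at most $h+m/r$ and the surplus is at least $(1-\xi)\theta$.
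\end{itemize}
The first and last records of a segment are \emph{stops}. In a high segment, so is every record whose surplus is at least $\kappa$ below that of the previous stop. We number the stops along the trace.

A \emph{stretch} is the part of a trace between consecutive stops of one segment. Its \emph{target} is the level of its last vertex. Its \emph{kind} consists of the word ``low'' or ``high'' and two numbers $t$ and $D$. Here $t$ is the least number $2^i\ell/\log^2n$, with $i\ge0$, that bounds its length. For a low stretch, $D=0$. For a high stretch, $D$ is the least number $2^i\kappa$, with $i\ge0$, that bounds the decrease in surplus from its first to its last vertex. There are $\oh(\kappa^2)$ kinds, and
\begin{equation}\label{eq:sums}
\sum t=\oh(\ell)\ \text{ over a trace},\qquad\sum D=\oh(\xi\theta+\kappa)\ \text{ over a high segment}.
\end{equation}
The \emph{request} of a stretch consists of its first vertex, the rank of that vertex, its kind, and its target.

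\subparagraph*{Third round of queries.}
Write the rank next to each record of a trace. An automaton with polynomially many states can read such an annotated walk and output its requests. It remembers the current vertex, the latest record, the latest stop, the first record of the current segment, and their ranks and distances from the start. It checks that ranks do not decrease and that the length is at most $\ell$. It outputs nothing from the first poor record on. Its state graph is acyclic.

For each terminal $z$ and each transition, query whether the trace of $z$ uses that transition. The answers form a unit flow for each $z$, consistent with $p$ and $N$. Decomposing these flows gives a measure $\mu$ on polynomially many annotated walks, which we also call traces. The traces of $z$ have total mass $w_z$. Let $f_z(v)\le1$ be the expected number of visits of a trace of $z$ to $v$.

An \emph{entry} $o$ is a directed edge together with a rank $h$. A trace has the entry $o$ if it enters a record of rank $h$ by this edge. Let $f_z(o)$ be the probability that a trace of $z$ has $o$, and let $p(o)=\sum_zw_zf_z(o)$. In a witness, a cohort of rank $h$ weighs at least $2^h$. Hence
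\begin{equation}\label{eq:spread}
f_z(o)\le2^{-h}p(o).
\end{equation}

For a trace $\gamma$, let $h(\gamma,a)$ be the rank of its first record of level above $a$. We discard the following traces.
\begin{itemize}
\item Those with a poor record. They have mass $\lesssim\zeta W$ by~\eqref{eq:level}.
\item Those whose rank grows by more than $m+\log(2/\zeta)$. In a witness, each such terminal has less than a $\zeta2^{-m}$ fraction of the weight, so these traces have mass at most $\zeta W$.
\item Those that make a request at a record $(v,h)$, where the request has mass below $\zeta N(v,h)$.
\item Those traces $\gamma$ of a terminal $z$ for which some value $h(\gamma,a)$ has probability below $\zeta$ among the traces of $z$.
\end{itemize}
Discarding restricts $\mu$ but does not change $p$, $N$ or $f_z$. From one segment to the next, the starting rank grows by more than $m/r$ or the starting surplus shrinks by a factor $1-\xi$. So every remaining trace has $\oh(r\kappa)$ segments.

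\subsection{Ladders and Climbs}\label{sec:ladders}

\begin{lemma}\label{lem:ladder}
After discarding mass $\lesssim\zeta W$, we can give every stretch a walk from its first vertex, called its \emph{ladder}, such that:
\begin{enumerate}
\item the ladder has length $\oh(\alpha t)$;
\item the ladders with target $g$ have $\lesssim2^{-g}W$ different last vertices;
\item all edges of the ladder lie in a base graph with degrees $K^2\kappa^{\oh(1)}\alpha c$, except for $\oh(1)$ edges called \emph{gates};
\item for each kind, every vertex $v$ lies on $\lesssim2^Dc(v)$ gates.
\end{enumerate}
For high kinds, the constants in the last two items do not depend on $\xi$, $\lambda$, $\theta_0$ or $\lambda^*$. For low kinds, they do not depend on $\lambda^*$.
\end{lemma}
\begin{proof}
\emph{Construction.} We treat each kind separately, in the network without $S$. We approach the targets one base-$K$ digit at a time, in rounds $k=k_0,\dots,0$, where $k_0=\oh(1)$ and $K^{k_0+1}>\log W$. Initially all requests are \emph{active}.

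In round $k$, make one call to Lemma~\ref{lem:stack} for each multiple $g$ of $K^k$. The call handles the active requests with targets in $[g,g+K^k)$. Its sources are $V_g$. Its terminals are the first vertices of these requests that are outside $V_g$, weighted by the mass they represent. It has depth bound $t$, size bound $m/r+\oh(\kappa)$, the parameter $D$ of the kind, and some $L\lesssim1$ determined below.

The edges at the roots of the resulting forests are the gates. For each $i\le q$, apply Lemma~\ref{lem:overlay} to the $i$th forests of all calls of the round, without their gates, with $d=K^k$ and $\omega=K^{k+1}$. Put the result in the base graph. Every request that was not lost now has a walk that ends in $V_g$ or at a new root. These walks have $\lesssim2^{-g}W$ ends in each call. Among the requests of a call with the same end, one with the largest target stays active and represents the others. The others continue backward along its walk, and then follow its ladder. After round $0$, the ladders stop at the ends.

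The requests of a call come from a single call of the previous round, whose parameter exceeds $g-K^{k+1}$. So there are $\lesssim2^{\omega-g}W$ terminals, as Lemma~\ref{lem:overlay} requires. In the first round this bound is trivial. Representatives never have smaller targets, so a ladder with target $g$ ends in a last-round call with parameter at least $g$. All four properties follow.

\emph{Correctness.} It remains to turn a refutation $(y,\pi)$ of a call into a cut. For each terminal $v$ of the call, fix one active request at $v$, with rank $h_v$ and surplus $\sigma_v$. Let $R$ be a witness of the original instance, and let $\sigma$ be an integer. Let $A_\sigma$ be the set of terminals $v$ with $\sigma_v=\sigma$ whose fixed request is made by some trace of $R$. Follow $R$ from each vertex of $A_\sigma$ up to the first vertex of $V_g$, and group these paths by their last edges.

Each group is a witness of the call. To bound its size, let $h$ be the rank of the cohort of its last edge. Each terminal of the group has a cohort of weight at least $2^{h-m/r}$ inside this cohort. Every original terminal lies in $\oh(\log n)$ cohorts. So the group has $2^{m/r+\oh(\kappa)}$ terminals. Each vertex lies in at most two groups. If $R_\sigma$ denotes their union, then
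\begin{equation}\label{eq:inner}
\sum_\sigma2^\sigma y(A_\sigma)\le2\sum_\sigma2^\sigma\pi(V(R_\sigma)).
\end{equation}

We bound both sides by statistics. The indicator $[v\in A_{\sigma_v}]$ is at least the weight of the traces of $R$ making the fixed request, divided by $6\cdot2^{h_v}$. By~\eqref{eq:surplus}, the answer for this weight is at least $\zeta2^{h_v-\sigma_v}$. So the left side of~\eqref{eq:inner} has a lower bound whose value on the answers is at least $(\zeta/6)\sum_vy(v)$.

For a low kind, $2^\sigma[u\in R_\sigma]\le2^{\theta_0}[u\in R]$. For a high kind, let $u$ be a non-root vertex of $R_\sigma$. On a stretch through $u$, the latest record at or before $u$ has level at least $\lev(u)$ and surplus above $\sigma-\kappa$. Its whole cohort passes through $u$. So~\eqref{eq:surplus} gives
\[
2^\sigma[u\in R_\sigma]\lesssim2^{-\lev(u)}p_R(u).
\]
A root of $R_\sigma$ is a record of surplus at least $\sigma-D$, so it satisfies the same bound with an extra factor $2^D$. By~\eqref{eq:level}, the right side of~\eqref{eq:inner} has an upper bound whose value on the answers is $\lesssim\sum_u\pi(u)c^+(u)/L$. Since $\sum_vy(v)>\sum_u\pi(u)c^+(u)$, we obtain a cut for a large enough $L\lesssim1$.
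\end{proof}

A ladder may end far from its trace. We next join several ladders of a high segment into one walk.

Let $i<k$ be stops in one high segment of $\gamma$, and let stretch $i$ be the one starting at stop $i$. The \emph{label} of $(\gamma,i,k)$ consists of $i$, $k$, the kind and the target $g$ of stretch $i$, the level of stop $k$, and the sums $\sum t$ and $\sum D$ over stretches $i,\dots,k-1$. There are $\lesssim1$ labels.

For each label with $k>i+1$ and each vertex $e$, consider the traces with this label whose ladder for stretch $i$ ends at $e$. If their mass is at least $\zeta2^g$, choose one of them, $\gamma^*$, in proportion to mass. Its stretch $i$ becomes an additional gate of that kind, called a \emph{bridge}. Unlike the other gates, a bridge is a whole path.

The \emph{climb} of $(\gamma,i,k)$ starts with the ladder of stretch $i$. If $k>i+1$, it continues backward along the ladder of the corresponding $\gamma^*$, crosses the bridge, and follows the climb of $(\gamma^*,i+1,k)$. The labels ensure that the climb has length $\oh(\alpha\sum t)$, that the values $D$ of its gates sum to $\oh(\sum D)$, and that its last ladder has the level of stop $k$ as target.

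The choices for different $i$ are independent, and each preserves the measure in expectation. So by Lemma~\ref{lem:ladder}, the traces with an undefined climb have expected mass $\lesssim\zeta W$. We discard them. All vertices of a bridge with target $g$ have level at most $g$. By~\eqref{eq:level} and the Chernoff bound, each vertex $v$ lies on $\lesssim c(v)$ bridges with high probability. We fix the bridges from now on.

The \emph{mass of a gate} is the mass of the traces that use it, summed over all their climbs if it is high, and over all their ladders if it is low. These masses sum to $\lesssim W$. Let $H_a$ consist of $V_a$, the terminals of weight at least $2^a$, the ends of ladders with target at least $a$, and the endpoints of gates of mass at least $2^a$. Then
\begin{equation}\label{eq:hubs}
|H_a|\lesssim2^{-a}W .
\end{equation}

\subsection{Itineraries}\label{sec:itin}

An \emph{excursion} from a terminal $z$ with \emph{entry class} $a_0$ is a closed walk from $z$ that is divided into parts by hubs $u_1,\dots,u_k$. The hubs have classes $a_1<\dots<a_k$, all above $a_0$, and $u_i\in H_{a_i}$. The part leaving $z$ has class $a_0$, and the part leaving $u_i$ has class $a_i$. The part from $u_k$ back to $z$ is the \emph{return walk}, and $a_k$ is the \emph{exit class}. An \emph{empty} excursion has $k=0$ and no edges. As in a route, each edge is marked new or lies in the base graph.

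An \emph{itinerary} of a trace $\gamma$ of $z$ is a sequence of excursions from $z$, followed by a final walk from $z$ to $S$. The first excursion is empty and has class $\lfloor\log w_z\rfloor$. If an excursion has exit class $a$, then the next excursion, or the final walk, has entry class
\begin{equation}\label{eq:next}
\max\bigl(a,h(\gamma,a)\bigr)+\lambda^* .
\end{equation}
Section~\ref{sec:gather} will justify this jump in class.

\begin{lemma}\label{lem:itin}
After discarding expected mass $\lesssim\zeta W$ and adding edges with degrees $\oh(\kappa)c$ to the base graph, we can give each trace a random itinerary such that:
\begin{enumerate}
\item it has $\oh(r\kappa)$ excursions and total length $\oh(\alpha+r\kappa)\ell$;
\item for all $a$ and $v$, the parts of class $a$ with a new edge at $v$ have mass $\lesssim2^{a-\lambda}c(v)$, where the hidden factor does not depend on $\lambda$.
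\end{enumerate}
\end{lemma}
\begin{proof}
We handle the segments of $\gamma$ in order, and write $a$ for the current class. When we reach the first record $v$ of a segment, or the source $v$, the following invariant holds:
\begin{center}
$a-\lambda^*$ is at least the rank of $v$, and at least the level of the previous record.
\end{center}
It holds after the first excursion. In each segment, we arrange that the entry class after its excursions is at least the level of its last record. By~\eqref{eq:next}, one more empty excursion then restores the invariant.

By the invariant, the walks of class $a$ from $z$ to $v$ along $\gamma$ have mass $\lesssim2^{a-\lambda^*}c$ at each vertex. This follows from~\eqref{eq:level} before $v$, and from~\eqref{eq:N} at $v$. When $v$ is the source, we use this walk as the final walk.

\medskip\noindent\textbf{Low segments.}
Consider the walk that follows $\gamma$ from $z$ to $v$ and then the ladder of the only stretch of the segment, if there is one. We make one excursion to each of the following hubs, going out and back along this walk:
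\begin{itemize}
\item the vertex $v$, with class $\lev(v)$;
\item in order, the start of each gate of the ladder, with class $\lfloor\log(\text{mass of the gate})\rfloor$;
\item the end of the ladder, with the target as class.
\end{itemize}
If the listed class does not exceed the entry class, the excursion is empty. The new edges are the gates and the edges of $\gamma$.

After the first of these excursions, $a\ge\lev(v)+\lambda^*$. A part of class $a$ crosses only gates of mass below $2^{a-\lambda^*+1}$. Each vertex $u$ lies on $\lesssim c(u)$ low gates. As $\lambda^*$ is chosen last, the second property holds for these parts. There are $\oh(1)$ excursions, of length $\oh(\alpha t+\ell)$.

\medskip\noindent\textbf{High segments: construction.}
Let $\theta$ be the starting surplus. We make one excursion, in \emph{steps}. We take a step as long as the last record of the segment has level at least $a+\theta/4$. Let $i$ be the last stop of the segment with level at most $a-\theta/10$. It exists by the invariant and~\eqref{eq:surplus}. Let $k$ be the first stop with level at least $a+\theta/4$. Let $o$ be the entry of the first record with level above $a-\theta/10$, let $h$ be its rank, and let $u$ be the tail of its edge. Then $u$ lies in stretch $i$, and by~\eqref{eq:surplus},
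\begin{equation}\label{eq:rank}
h\ge a+0.8\theta .
\end{equation}

The \emph{tooth} of the step is the climb of $(\gamma,i,k)$, cut off just before its first gate of mass at least $2^{a+\theta/4}$. The class after the step is the integer part of the logarithm of this mass. If there is no such gate, the tooth is the whole climb, and the new class is the level of stop $k$.

The \emph{descriptor} of the step consists of $o$, $a$, $\theta$, $i$, $k$, the new class, and the sums $\sum t$ and $\sum D$ over stretches $i,\dots,k-1$. For each $o$ there are $\lesssim1$ descriptors. For each step, independently, draw a \emph{copy} $\gamma'$ from $\mu$, conditioned on having a step with the same descriptor. We discard $\gamma$ if one of its descriptors has mass below $\zeta p(o)$. Copies are drawn from the measure before this last discarding.

The \emph{arm} of the step starts at $u$, follows $\gamma'$ back to its stop $i$, and then follows the tooth of $\gamma'$. Its end is the hub of the step. The excursion walks up $\gamma$ from $z$, goes out and back along each arm in turn, and returns down $\gamma$ to $z$. The edges taken from $\gamma$ and from the copies are new. The gates will be put in the base graph below.

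When the steps end, the last record has level below $a+\theta/4$. If its level is above $a$, then the first record above $a$ lies in the segment, and $h(\gamma,a)\ge a+0.8\theta$ by~\eqref{eq:surplus}. In either case, the next entry class exceeds the level of the last record, as required.

\medskip\noindent\textbf{High segments: length and load.}
Each stretch lies between stops $i$ and $k$ for only $\oh(1)$ steps. To see this, let $g<g'$ be the levels of its ends. It is involved exactly when $g-\theta/4<a<g'+\theta/10$. Each step raises $a$ by at least $\theta/4-1$, so all but $\oh(1)$ of these steps satisfy $g+\theta/10\le a\le g'-\theta/4$. In such a step, the climb is just the ladder of this stretch. The ladder has $\oh(1)$ gates, so the new class takes one of $\oh(1)$ values.

It follows that the excursion has length $\oh(\alpha\sum t+\ell)$, with the sum taken over the segment. By~\eqref{eq:sums}, the values $D$ of its gates sum to $\oh(\xi\theta+\kappa)$.

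The new edges of a part of class $a$ touch only vertices of level at most $a-\theta/10$. For each descriptor, the copies are distributed like the traces with that descriptor. So by~\eqref{eq:level}, these parts have mass $\lesssim2^{a-\theta/10}c(v)$ at $v$.

\medskip\noindent\textbf{High segments: no gate is likely.}
The \emph{type} of an excursion consists of $z$, the index of the segment, $\theta$, the entry and exit classes, and $\sum t$ over the segment. Discard the traces with a type of mass below $\zeta w_z$.

Fix a type and a gate $e$. For a descriptor $d$ with entry $o$, write $\mu(d)$ for its mass, and $\mu(d,e)$ for the mass of those traces with descriptor $d$ whose tooth uses $e$. By~\eqref{eq:spread},
\[
\Pr[\text{the excursion uses }e\mid\text{type}]\lesssim\sum_df_z(o)\frac{\mu(d,e)}{\mu(d)}\lesssim\sum_d2^{-h}\mu(d,e).
\]
For fixed $a$, the values $\mu(d,e)$ sum to at most the mass of $e$. They vanish unless this mass is below $2^{a+\theta/4}$. By~\eqref{eq:rank}, the probability is therefore $\lesssim2^{-\theta/2}$.

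\medskip\noindent\textbf{High segments: opening the gates.}
First we shorten each excursion. If a vertex lies on three gates of one tooth, we cut out the part between the first and the last of them. If gates of two non-consecutive teeth share a vertex, we drop the teeth and hubs between them, and go from one hub to the other through that vertex. This creates no new edges. After repeating these operations, each vertex lies on at most four gates of the excursion.

Now \emph{open} each high gate independently with probability $2^{-D}/\log^{\oh(1)}n$. We choose the power of $\log n$ so that the expected number of open gates at each $v$ is at most $c(v)$. Put an open gate in the base graph unless one of its vertices $v$ lies on at least $C\kappa c(v)+4$ open gates. Call an excursion \emph{open} if all its gates are open, and \emph{usable} if all of them are in the base graph.

Since $D\ge\kappa$, an excursion is open with probability at least $2^{-\oh(\xi\theta+\kappa)}$. By the choice of $\xi$ and $\theta_0$, this is at least $2^{-\theta/100}$. Given that it is open, it is usable with probability at least $1-\zeta$, by Observation~\ref{obs:load} applied to the other gates.

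For a random excursion $\omega$ of a fixed type, consider
\[
X=\mathbb E_\omega\left[\frac{[\omega\text{ is open}]}{\Pr(\omega\text{ is open})}\right].
\]
As a function of the openings, $X$ has mean $1$. Two independent excursions of the type share a gate with probability $\lesssim2^{-\theta/2}$. So the variance of $X$ is $\lesssim2^{-\theta/2+\theta/100}$, which is at most $\zeta$. The excursions that are open but not usable contribute at most $\zeta$ to $X$ in expectation. Hence, with probability $1-\oh(\zeta)$, the usable ones contribute at least $1/2$. They then form at least a $2^{-\theta/100-1}$ fraction of the type.

Discard the types for which this fails. Give each remaining trace a random usable excursion of its type. The entry class, the exit class and the length bound are unchanged. The mass at $v$ grows to $\lesssim2^{a-\theta/10+\theta/100}c(v)\le2^{a-\lambda}c(v)$. Summing the lengths over all segments with~\eqref{eq:sums} completes the proof.
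\end{proof}

To keep these distributions explicit, we replace the random excursions of each trace, and later its random itineraries, by polynomially many independent samples. Every bound that we use is an upper bound of at least $n^{-\oh(1)}$ on the expectation of a bounded function. With high probability, sampling preserves all of them up to a factor $2$.

\subsection{Gathering Terminals}\label{sec:gather}

\begin{lemma}\label{lem:gather}
For each pair $(a,h)$, let $Z_{a,h}$ be a multiset of $\lesssim2^{-a}W$ terminals, with multiplicities $\lesssim1$. Suppose that:
\begin{enumerate}
\item a trace $\gamma$ of any $z\in Z_{a,h}$ has $h(\gamma,a)=h$ with probability at least $\zeta$;
\item $\sum_{z\in Z_{a,h}}f_z(v)\lesssim c(v)$ whenever $\lev(v)\le a$.
\end{enumerate}
Then we can find a cut, or a subgraph with degrees $r^{\oh(1)}c$ and sets $B_b$ of size at most $2^{-b}W$ with the following property. All but $\zeta2^{-a}W$ members of each $Z_{a,h}$ lie within distance $r^{\oh(1)}\ell$ of $S\cup B_{\max(a,h)+\lambda^*}$.
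\end{lemma}
\begin{proof}
Let $\rho\lesssim1$ be a large power of two. Use Lemma~\ref{lem:merge} to cluster each $Z_{a,h}$ around at most $\zeta2^{-a}W/(2\rho)$ centers, setting aside the members that get close to $S$. Split the clusters into \emph{teams} of exactly $\rho$ members, and drop the leftovers.

We merge teams in rounds. For each pair $(a,h)$ we keep a number $b$, initially $a+\log\rho$. Every team has exactly $2^{b-a}$ members, of which $\rho$ are its \emph{ports}. So there are $\lesssim2^{-b}W$ teams. No hidden factor in the analysis of a round depends on $\rho$. A pair takes part in a round if $h-b>C\kappa$, where $C$ is large in terms of $\rho$ and the constant $\delta$ of Lemma~\ref{lem:growth}.

\emph{One round.} Let $\hat c=\lceil c/\log n\rceil$. If $d(v)$ is the degree used at $v$ so far in this round, the \emph{price} of $v$ is
\[
\pi(v)=\frac1{\hat c(v)}\left(\Bigl(1+\frac1{\beta\hat c(v)}\Bigr)^{d(v)}-1\right).
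\]
Process the pairs by decreasing $b$. Let $k$ be the largest power of two that is at most $2^{\delta(h-b)}/\rho$. Then $k\ge\max(\rho,2^{\delta(h-b)/2})$.

Repeatedly apply Lemma~\ref{lem:growth} to the ports of the teams not yet merged in this round. Use exponent $h-b$, capacities $\hat c$, lengths $\len(uv)+\ell(\pi(u)+\pi(v))$, and depth $3\ell$. A tree that is found contains ports of $k$ teams. Prune it to one port of each of these teams and add it to the subgraph. Merge the $k$ teams, and make $\rho$ of these ports the ports of the new team. When no tree is found, drop the unmerged teams and increase $b$ by $\log k$.

Every path in an added tree has price at most $3\beta$. So a vertex is used only while its price is at most $3\beta$, which gives $d=\oh(\beta\hat c\log(2\beta\hat c))=\oh(\beta\kappa)c$. Let $\Phi=\sum_v\hat c(v)\pi(v)$. A tree with degrees $e(v)\le\beta\hat c(v)$ raises $\Phi$ by at most
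\[
\frac2\beta\sum_ve(v)\Bigl(\pi(v)+\frac1{\hat c(v)}\Bigr)\lesssim k .
\]
Because of the order of the pairs, $\Phi\lesssim2^{-b}W$ while a pair with parameter $b$ is processed.

\emph{Few teams are dropped.} Let $P$ be the multiset of ports of unmerged teams at the moment when no tree is found. Consider a witness $R$. Call $z\in P\cap U(R)$ \emph{relevant} if its trace $\gamma$ has $h(\gamma,a)=h$. Call it \emph{cheap} if the vertices of level at most $a$ on $\gamma$ have total price at most $1$.

Group the cheap relevant terminals by the cohort of their first record above level $a$. Their traces before that record form a binary tree of modified depth at most $3\ell$. So each group has fewer than $2^{h-b}$ distinct terminals. There are $\lesssim2^{-h}w(U(R))$ cohorts of rank $h$. Hence every witness satisfies
\[
\#\{\text{relevant }z\in P\}\le\sum_{z\in P}\ \sum_{v:\,\lev(v)\le a}\pi(v)[v\text{ is on the trace of }z]+2^{-b}w(U(R))\log^{\oh(1)}n .
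\]
This is an inequality among our statistics. If it is not a cut, the two hypotheses give $\zeta|P|\lesssim\Phi+2^{-b}W\lesssim2^{-b}W$. The dropped teams then have $2^{b-a}|P|/\rho\lesssim2^{-a}W/\rho$ members.

Each round shrinks $h-b$ by a constant factor, so there are $\oh(\kappa)$ rounds. For large $\rho$, they drop at most $\zeta2^{-a}W/2$ members of each $Z_{a,h}$. Each round adds at most $3\beta\ell$ to the distance from a member to the ports of its team. At the end, $\max(a,h)+\lambda^*-b\le\oh(\kappa)$. A last application of Lemma~\ref{lem:merge}, to one port of each team, gives the required sets.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We turn the itineraries into routes, in $J=\oh(r\kappa)$ stages. Before stage $j$, we have a measure $\nu_j$ on partial routes. Each partial route \emph{carries} a trace with an itinerary. Its last hub has the entry class of the $j$th excursion of that itinerary, and is joined to the terminal of the carried trace by a base walk of length $r^{\oh(1)}\ell$. This need not be the terminal at which the route began. Initially $\nu_1=\mu$, and the only hub is the terminal itself.

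\emph{A stage.} Extend each route by its base walk and by its $j$th excursion, up to the last hub. If the excursion is empty, do not extend the route, and regard the base walk as the return walk. If the itinerary has reached its final walk, append the base walk and the final walk, which completes the route.

Group the other routes by their last hub, their exit class $a$, and the remaining length of their itinerary. This length includes the return walk, and each part is rounded up to a multiple of $\ell/\log^2n$. Split each group into \emph{chunks} of mass $2^a$ and one smaller chunk. Discard the chunks of mass below $\zeta2^a$. By~\eqref{eq:hubs} and Lemma~\ref{lem:gather}, there are $\lesssim2^{-a}W$ hubs of class $a$, so this loses mass $\lesssim\zeta W$.

In each chunk, independently choose one route in proportion to mass. All routes of the chunk adopt its trace $\gamma$ and its itinerary. Add its return walk to the base graph, and put the terminal of $\gamma$ in $Z_{a,h(\gamma,a)}$. If a new edge of the return walk meets an overloaded vertex, discard the chunk instead.

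Apply Lemma~\ref{lem:gather} and add its subgraph to the base graph. Discard the chunks whose terminals it drops. Extend the other routes along the return walk and then, within that subgraph, to $S$ or to a hub of the class given by~\eqref{eq:next}. This link has no new edges.

\emph{The random choices preserve our bounds.} Let $0\le\varphi\lesssim1$ be a function of the carried trace and itinerary that vanishes unless the $j$th entry class is at most $a$. In an earlier stage, a chunk can contribute to $\varphi$ only if its class is at most $a-\lambda^*$. So the total of $\varphi$ after that stage is bounded by a sum of independent terms of size $\lesssim2^{a-\lambda^*}$, whose mean is at most the total before the stage. By the Chernoff bound, with high probability the stage increases the total by at most a factor $1+1/J$ and an additive term $\lesssim2^{a-\lambda^*}$. Therefore
\begin{equation}\label{eq:dom}
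\nu_j(\varphi)\lesssim\mu(\varphi)+2^{a-\lambda^*}.
\end{equation}

We use~\eqref{eq:dom} three times. First, the load bound of Lemma~\ref{lem:itin} holds for the parts used in stage $j$ under $\nu_j$. Chunks have mass at least $\zeta2^a$ and $\lambda$ is large, so Observation~\ref{obs:load} applies to the chosen return walks. They add degrees $\oh(\kappa)c$, and the chunks discarded for overload have expected mass at most $\zeta W$.

Second, take $\varphi=f_z(v)$ on itineraries whose $j$th exit class is $a$, where $z$ is the carried terminal and $\lev(v)\le a$. Then $\mu(\varphi)\le p(v)\le2^{a+1}c(v)$. Another Chernoff bound gives the second hypothesis of Lemma~\ref{lem:gather}.

Third, take $\varphi$ to be the indicator of one terminal $z$ on the same itineraries. Its total is at most $w_z\le2^{a+1}$, which bounds the multiplicities. The first hypothesis of Lemma~\ref{lem:gather} holds by our initial discarding.

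\emph{Conclusion.} After $J$ stages, all remaining routes are complete. Adopting an itinerary does not change the remaining length, so they have length $(\oh(\alpha)+r^{\oh(1)})\ell$. They satisfy both hypotheses of Lemma~\ref{lem:link}. After applying that lemma, the graph has degrees $(K^2\kappa^{\oh(1)}\alpha+r^{\oh(1)})c$.

The routes starting at $z$ have mass at most $w_z$, and the total expected loss is at most $\eta W/4$. So with probability at least $1/2$, we find a cut or a subgraph as required. We can check the subgraph and repeat if necessary. Lemma~\ref{lem:query} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
Suppose first that $m\le r^2$. Consider the linear program in which each terminal sends one unit of flow to $S$ along paths of length at most $\ell$, with at most $2^mc(v)$ units through each $v$. If it is infeasible, its dual gives a refutation, as in Lemma~\ref{lem:merge}.

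Otherwise, let $A_a$ be the set of terminals with $\lfloor\log w_z\rfloor=a$, and apply Lemma~\ref{lem:merge} with $t=m+\lambda$. Its subgraph is the base graph. The route of $z\in A_a$ starts with class $a$ and goes in the base graph to $S$ or to a hub of class $a+t$ in $B_a$. In the latter case, it returns to $z$ and follows a random flow path. The links of class $a+t$ with a new edge at $v$ have mass at most $2^{a+1+m}c(v)$. So Lemma~\ref{lem:link} gives quality $r^{\oh(1)}$.

For general $m=\oh(\log n)$, we reach this case after at most $2/\eps$ applications of Lemma~\ref{lem:step}. The quality is at most
\[
\bigl(K^2\kappa^{\oh(1)}\bigr)^{2/\eps}\,r^{\oh(1)}=\log^{\oh(\eps)}n .
\]
Each level of the recursion makes polynomially many calls to the next, so the running time is polynomial. A cut can be invalid only if a call to Lemma~\ref{lem:growth} wrongly fails, which has probability at most $2^{-n}$ per call. Every other randomized step is checked and repeated.
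\end{proof}

\section{Concluding Remarks}\label{sec:end}

We have shown that \telebr on general undirected graphs can be approximated within $\oh(\log^\eps n)$ in polynomial time, for every fixed $\eps>0$. This is below the $\Omega(\sqrt{\log n})$ hardness known for directed graphs~\cite{EK05}. The proof uses undirected edges throughout, since ladders, copies and return walks are all traversed backward.

Our result does not decide whether a constant factor is possible. The exponent of the running time grows quickly as $\eps$ decreases, so we cannot let $\eps$ tend to zero. It would be interesting to obtain a factor of $(\log\log n)^{\oh(1)}$ in polynomial time, and to find a deterministic algorithm or one that avoids the ellipsoid method.

\end{document}
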